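# Confinement and convergence to equilibrium for aggregation–diffusion equations with bounded potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_t\rho=\Delta\rho^m+\nabla\cdot(\rho\nabla W*\rho)$ with a radial attractive potential that may be bounded at infinity. For $m>2$, in every dimension, we prove that the second moment stays bounded and that every solution converges to the unique steady state. We assume no symmetry or smallness of the data and no lower bound on the attraction at infinity. Under any polynomial lower bound, compactly supported solutions stay in a fixed ball. For the three-dimensional Keller–Segel equation with $m\ge3/2$, we prove that every solution converges to the ground state up to translations.

## 1. Introduction

Does a population with short-range repulsion and long-range attraction stay together? Balagué, Carrillo and Yao [1] proved that supports stay bounded for mildly singular repulsive–attractive kernels $W(x)=w(|x|)$ with $rw'(r)\to\infty$. Their "final goal" was to treat potentials that are bounded at infinity. For these, the energy does not prevent mass from escaping.

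The same obstruction is the main open point in the long-time theory of the standard model with local repulsion,
$$\partial_t\rho=\Delta\rho^m+\nabla\cdot(\rho\,\nabla W*\rho)\quad\text{in }\mathbb R^d,\qquad w'>0.\tag{1}$$
Its steady states are radially decreasing [2], and they are unique up to translation when $m\ge2$ [3]. The best results we know on the dynamics are the following.

- Carrillo, Hittmeir, Volzone and Yao [2] proved convergence for the unbounded logarithmic potential in the plane.
- Kim and Yao [4] proved convergence of radial solutions for Newtonian-type potentials. For non-radial Keller–Segel solutions in $d\ge3$, convergence is listed as open by Lisini and Mainini [8].
- Shu [5] proved convergence, with a rate, for bounded potentials in $d=1$. He assumes even data below an energy threshold, $w'\ge c(1+r)^{-s}$ and $m>\max(2,s)$. He also proved tightness of radial solutions in $d=2$ [6].
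- Deng [7] proved bounded support and exponential convergence in $d=1$ for potentials growing faster than $r^{1/2}$. He lists the support bound as open even for logarithmic growth.

We make the following assumption.

**(W)** $w\in C^2([0,\infty))\cap C^\infty((0,\infty))$, $w'>0$ on $(0,\infty)$, $w'(r)\to0$ as $r\to\infty$, and $w''$ is bounded. Either $w$ is concave for large $r$, or $w$ is bounded and $w''(r)\le Crw'(r)$ for $r\ge1$.

The last inequality holds in both cases. Examples are $-e^{-|x|}$, $-e^{-|x|^2}$, $-(1+|x|)^{-s}$, and potentials with $\log$ or $\log\log$ growth.

Initial data are bounded probability densities with finite second moment $M_2=\int|x|^2\rho$.

**Theorem 1.** *Let $d\ge1$ and $m>2$, assume (W), and let $\rho$ solve (1).*

*(a) $\sup_{t\ge0}M_2(t)<\infty$.*

*(b) As $t\to\infty$, $\rho(t)$ converges in $L^1\cap L^\infty$ to the unique steady state with the same mass and centre of mass.*

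*(c) If $\rho_0$ has compact support, every moment is bounded uniformly in time. If also $w'(r)\ge cr^{-s}$ for $r\ge1$ and some $c,s>0$, then the support stays in a fixed ball.*

The condition $m>2$ cannot be relaxed to $m\geq2$. If $m=2$ and $\|W\|_{L^1}<2$, then
$$M_2'\ge d(2-\|W\|_{L^1})\int\rho^2\ge cM_2^{-d/2},$$
so $M_2\to\infty$.

**Theorem 2.** *Let $d=3$, $W=-1/|x|$ and $m\ge3/2$. Let $\rho_\infty$ be the radial minimizer of the free energy. For every solution there are points $z(t)$ such that $\rho(t,\cdot+z(t))\to\rho_\infty$ in $L^1\cap L^\infty$.*

By scaling, this covers every mass. It includes the exponents $m=5/3$ and $m=2$.

The method also applies to the particle system of [1] when the repulsion is weak, with no growth condition at infinity.

**Proposition 3.** *Let $R,\delta>0$. Suppose $w'\ge-\delta$ on $(0,R)$, $w'\ge48\delta$ on $[R,10R]$, and $w'\ge0$ beyond. Every locally Lipschitz solution of*
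$$\dot x_i=-\sum_{j:\,x_j\ne x_i}m_j\nabla W(x_i-x_j),\qquad m_i\geq0,\quad \sum m_i=1,$$
*satisfies $M_2(t)\le M_2(0)+9R^2$.*

We obtain no convergence rates. Theorem 2 leaves open $4/3<m<3/2$, dimensions $d\ge4$, and the convergence of $z(t)$. The conjecture of [1] for the Morse kernel, whose repulsion is nonlocal and not weak, is not settled here.

**Method.** The second moment is not monotone, because a cluster can expand. We replace $|x|^2/2$ by a convex function that is affine on a family of balls, and we *maximize over the positions of the balls*. At a maximizer every isolated cluster lies in a ball, where its pressure is invisible. The remaining mass is dilute and has comparable mass nearby, so for $m>2$ attraction dominates its pressure. This gives a Lyapunov functional within a bounded distance of $M_2/2$.

Convex moments were used in [1, 5]. The identity in Section 3, on which Theorem 2 rests, is an infinitesimal form of the continuous Steiner symmetrizations of [2, 5].

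## 2. Standard facts

Write $\nabla\Phi=\nabla W*\rho$ and $p=\frac m{m-1}\rho^{m-1}$, and set
$$\rho v=-\nabla\rho^m-\rho\nabla\Phi,\qquad D=\int\rho|v|^2,\qquad E=\int\frac{\rho^m}{m-1}+\frac12\int\rho\,W*\rho .$$
For a set $B$, $\rho(B)$ denotes its mass.

A *solution* is a narrowly continuous curve of uniformly bounded probability densities with finite second moments. It solves $\partial_t\rho+\nabla\cdot(\rho v)=0$ in distributions and satisfies $E(t)+\int_s^tD\le E(s)$ for $s<t$. For existence and uniform boundedness see [9, 10] under (W), where $W$ is semiconvex, and [8] in the Newtonian case.

The centre of mass is conserved, and $M_2'=2\int\rho v\cdot x$. Since $E$ is bounded below, $\int_0^\infty D\,dt<\infty$. The field $\nabla\Phi$ is bounded, and under (W) so is $\nabla^2\Phi$. We use four further facts.

**(F1)** Since the drift is bounded, there are $\alpha\in(0,1)$ and $A$ with $\|\rho(t)\|_{C^\alpha(\mathbb R^d)}\le A$ for all $t\ge1$ [10].

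**(F2)** Assume (W) and let $a>0$. Then $\rho^{(m+a)/2}\in L^2_{\rm loc}([1,\infty);H^1)$. For $\chi\in C_b^2$, the function $\int\chi\rho^{1+a}$ is absolutely continuous in time, with derivative
$$\mathcal S_\chi=-c_1\int\chi|\nabla\rho^{(m+a)/2}|^2+\int\Big(c_2\rho^{m+a}\Delta\chi-\rho^{1+a}\nabla\chi\cdot\nabla\Phi+a\chi\rho^{1+a}\Delta\Phi\Big).$$
Here $c_1=4ma(1+a)/(m+a)^2$ and $c_2=m(1+a)/(m+a)$. This is the usual energy identity. It follows by testing with $\chi$ times a regularization of $\rho^a$ and using the chain rule of [11].

**(F3)** A *steady state* is a nonzero, nonnegative $\rho\in L^1\cap C^\alpha$ with $\nabla\rho^m=-\rho\nabla\Phi$. In the setting of Theorem 1 there is at most one of mass one, up to translation [3]. The same holds in the setting of Theorem 2, where it is the minimizer of $E$ [2, 12]. In that setting, minimizing sequences are precompact in $L^1$ up to translations [13].

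**(F4)** With a given bounded Lipschitz drift, the porous medium equation has finite speed of propagation and a comparison principle; see [11, 14].

Let $\mathcal X$ be the set of probability densities with $M_2<\infty$, $D<\infty$ and $\|\rho\|_{C^\alpha}\le A$. Then $\rho(t)\in\mathcal X$ for almost every $t\ge1$. Constants $c,C$ may depend on $d,m,W,\alpha,A$.

Put $N=2+2d/\alpha$. By Hölder continuity,
$$\rho(x)^N\le C\rho(B_1(x))^2\qquad(\rho\in\mathcal X).\tag{2}$$

**Compactness.** If $\rho_n\in\mathcal X$ and $D(\rho_n)\to0$, a subsequence converges locally uniformly to zero or to a steady state of mass at most one. Indeed, Arzelà–Ascoli applies and $\|\rho_nv_n\|_1\le D(\rho_n)^{1/2}$. The drifts converge because $\nabla W$ is locally integrable and vanishes at infinity.

## 3. A chord identity

In this section $W$ satisfies (W) or is Newtonian. Let $\nu$ be Lebesgue measure on $\{(x,h):0<h<\rho(x)\}$. Fix a unit vector $e$ and $\epsilon\ge0$.

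If $h>\epsilon$, let $I(x,h)$ be the component of $\{\rho>h\}\cap(x+\mathbb Re)$ containing $x$. It is bounded because $\rho$ vanishes at infinity. If $h\le\epsilon$, let $I(x,h)=\{x\}$.

Let $\ell$ be the length of $I$ and $\zeta$ the $e$-coordinate of its midpoint. Primes refer to a second point $(x',h')$. Let $\mathcal K$ be the mean of $\partial_eW(y-y')$ over $(y,y')\in I\times I'$.

**Lemma 4.** *Almost everywhere, $\mathcal K$ has the strict sign of $\zeta-\zeta'$. Suppose that either $\rho\in\mathcal X$, $\epsilon>0$ and $f(s)=s$, or $\rho$ is steady, $\epsilon=0$ and $f=\arctan$. Then*
$$\int f(\zeta)\,v\cdot e\,d\nu=-\int\min(\rho,\epsilon)f(x\cdot e)\,\partial_ep\,dx-\frac12\iint\big(f(\zeta)-f(\zeta')\big)\mathcal K\,d\nu\,d\nu'.\tag{3}$$

*Proof.* On $\{\rho>0\}$ we have $v=-\nabla p-\nabla\Phi$. On a chord with $h>\epsilon$, $\zeta$ is constant and $p$ has equal values at the two ends. So these chords contribute nothing to the pressure term. In the term containing $\Phi$, average over $I\times I'$ and symmetrize. This gives (3). The integrals converge absolutely, since $|f(\zeta)|\le C_{\rho,\epsilon}(1+|x|)$ in the first case and $f$ is bounded in the second.

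For $y,y'$ uniform on $I,I'$, write $y-y'=(\delta+X)e+y_\perp$ with $\delta=\zeta-\zeta'$. The vector $y_\perp$ is fixed. The variable $X$ is either zero or has an even density $k$ that is nonincreasing on $(0,\infty)$.

The function $g(u)=\partial_eW(ue+y_\perp)$ is odd and positive for $u>0$. This settles the case $X=0$. Otherwise, for $\delta>0$,
$$\mathcal K=\int_0^\infty g(u)\big(k(u-\delta)-k(u+\delta)\big)\,du>0,$$
because the bracket is nonnegative and has integral $\mathbb P(|X|<\delta)>0$. ∎

**Lemma 5.** *Assume (W) and $m>2$. The supports of all steady states of mass at most one have diameter bounded by a constant depending only on $d,m,W$.*

*Proof.* We first recover the symmetry theorem of [2]. By Lemma 4, $\zeta$ is almost everywhere constant for each $e$. So $\rho$ is symmetric and nonincreasing about a hyperplane normal to $e$. Place the origin at the intersection of these hyperplanes for the coordinate directions. Then $\rho$ is even, so every such hyperplane contains the origin. Thus $\rho$ is radial and nonincreasing.

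Let $g_s(r)$ be the radial component of $\nabla W*\mathbf 1_{B_s}$ at $x=re$. The set $B_s\cap B_s(2x)$ is symmetric about $x$ and contributes zero. The rest of $B_s$ lies in $\{y\cdot e<r\}$, so $g_s(r)>0$. If $r\ge3$ and $|r-s|\le1$, this remaining set contains $B_{1/2}((r-2)e)$. Hence $g_s(r)\ge c_0>0$ in that range.

Suppose $r\ge3$ and $\rho(r+1)>0$. Decompose $\rho$ into its level sets and integrate $-\partial_rp=\partial_r\Phi>0$ over $[r,r+1]$. This gives $\rho(r)>\rho(r+1)$ and
$$c_0\big(\rho(r)-\rho(r+1)\big)\le p(r)-p(r+1)\le m\rho(r)^{m-2}\big(\rho(r)-\rho(r+1)\big).$$
Since $\rho(r)\le Cr^{-d}$ and $m>2$, this bounds $r$. ∎

## 4. The pressure of dilute, non-isolated mass

In Sections 4–6 we assume (W) and $m>2$. Set
$$\beta=\frac{m-2}d,\qquad a=\frac{3\beta}2,\qquad V(x)=\int|x-y|\,w'(|x-y|)\rho(y)\,dy .$$
Fix an integer $q\ge3$ with $(q-2)\beta/32\ge2N$.

**Lemma 6.** *Let $\rho\in\mathcal X$. Let $0\le\eta\le1$ and $\omega>0$ be smooth, with*
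$$|\nabla\eta|+|\nabla^2\eta|+\frac{|\nabla\omega|+|\nabla^2\omega|}\omega\le K.$$
*Suppose that $\rho(x)\le H$ and $\rho(B_1(x))\le KV(x)$ on $\{\eta>0\}$. Put $\chi=\omega\eta^q$, and assume the integrals below are finite. Then for every $\delta>0$,*
$$K\int\omega\eta^{q-1}\rho^m+\mathcal S_\chi\le\delta\int\chi\rho V+C_{K,\delta}\,H^{2N}\int\omega\rho .\tag{4}$$

*Proof.* The left side is at most $C\int\omega\rho$, and it vanishes if $H=0$. So we may assume that $H$ is positive and small. Put
$$\tau=H^{\beta/32},\qquad\Gamma=\int\chi\rho V,\qquad\mathcal I=\int\chi|\nabla\rho^{(m+a)/2}|^2,\qquad P=\int_{\eta>2\tau}\chi\rho^m .$$
Over distances at most $H^{7\beta/8}$, the function $\eta$ changes by at most $\tau$. On sets of that diameter which meet $\{\eta>2\tau\}$, $\chi$ is therefore positive and varies by a bounded factor.

*Step 1: reduction to $P$.* Apart from the negative term $-c_1\mathcal I$, the region $\{\eta\le3\tau\}$ contributes at most
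$$C\tau^{q-2}\int\omega\rho\le CH^{2N}\int\omega\rho.$$
On $\{\eta>3\tau\}$ we have
$$\omega\eta^{q-1}+|\nabla\chi|+|\Delta\chi|\le C\tau^{-2}\chi,\qquad|\nabla\Phi|\le C\rho(B_1(x))+V\le CV.$$
Hence the terms without $\Delta\Phi$ contribute at most $C\tau^{-2}(P+H^a\Gamma)$ there.

Let $d\ge2$. By (W), $\Delta W\le C/r$ for $r\le1$ and $\Delta W\le Crw'$ for $r\ge1$. Where $\eta(x)>0$ and $\rho(x)>0$, this gives
$$\Delta\Phi(x)\le C\rho(x)^{-\beta}V(x)+C\int_{|x-y|<\rho(x)^\beta}\frac{\rho(y)}{|x-y|}\,dy .$$
Multiply by $\chi\rho^{1+a}$ and integrate over $\{\eta>3\tau\}$. The first term gives at most $CH^{\beta/2}\Gamma$.

In the second term, $\eta(y)>2\tau$ and $\chi(x)\le C\chi(y)$. Replace both densities by the larger one, and integrate over the point carrying the smaller one. The result is at most
$$C\int_{\eta>2\tau}\chi\rho^{2+a+\beta(d-1)}=C\int_{\eta>2\tau}\chi\rho^{m+\beta/2}\le CP.$$
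For $d=1$ the same bound follows from $\Delta\Phi\le2w'(0)\rho+CV$ and $2+a=m+\beta/2$.

The left side of (4) is therefore at most
$$-c_1\mathcal I+CH^{\beta/2}\Gamma+CH^{-\beta/16}P+CH^{2N}\int\omega\rho.\tag{5}$$

*Step 2: $P\le CH^{\beta/8}(\Gamma+\mathcal I)$.* Let $h=2^{-j}H$ with $j\ge1$. Tile space by cubes of diameter $\lambda=h^{7\beta/8}$. For a cube $Q$ meeting $\{\eta>2\tau\}$, put $Q_h=Q\cap\{h<\rho\le2h\}$.

If $\rho>h/2$ on at least half of $Q$, then $V\ge\rho(Q)/K\ge ch\lambda^d$ on $Q$. Since $h^{m-1}=h^{\beta d/8}h\lambda^d$,
$$\int_{Q_h}\rho^m\le Ch^{\beta/8}\int_Q\rho V.$$

Otherwise $\big(\rho^{(m+a)/2}-(h/2)^{(m+a)/2}\big)_+$ vanishes on half of $Q$. Poincaré's inequality then gives
$$\int_{Q_h}\rho^m\le C\lambda^2h^{-a}\int_Q|\nabla\rho^{(m+a)/2}|^2,\qquad\lambda^2h^{-a}=h^{\beta/4}.$$

Insert the weight $\chi$ and sum over $Q$ and $j$. This proves the claim. Substituting it in (5) proves (4) for small $H$. ∎

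## 5. The Lyapunov functional

Fix $R\ge2$ larger than the diameter bound of Lemma 5, with $R^2\ge A^a$. Let $\eta_0$ be smooth and nondecreasing, equal to $0$ on $[0,4R]$ and to $1$ on $[5R,\infty)$. Put
$$\theta=\eta_0^q,\qquad b(s)=\frac12\int(r^2-s^2)_+\,\theta'(r)\,dr .$$
The function $b$ is nonincreasing and vanishes for $s\ge5R$. It satisfies $b(0)\le\frac{25}2R^2$ and $b(R)-b(2R)=\frac32R^2$.

Call $Z\subset\mathbb R^d$ *separated* if its points are at least $12R$ apart. The empty set is allowed. With $d_Z=\operatorname{dist}(\cdot,Z)$, define
$$\phi=\tfrac12|x|^2+b(d_Z),\qquad\chi=\theta(d_Z),$$
$$F_Z(\rho)=\int\phi\rho+\int\chi\rho^{1+a},\qquad F(\rho)=\max_{Z\text{ separated}}F_Z(\rho).$$
The maximum exists by dominated convergence, since every sequence of separated sets has a locally convergent subsequence. Clearly
$$\tfrac12M_2\le F\le\tfrac12M_2+14R^2.\tag{6}$$

Fix $\rho\in\mathcal X$ and a maximizing $Z$. Write $\Omega_r=\{d_Z>r\}$.

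**Lemma 7 (uncovered mass is not isolated).** *For $x\in\Omega_{3R}$,*
$$\rho(B_R(x))\le27\,\rho\big(B_{17R}(x)\setminus B_R(x)\big)\le CV(x).\tag{7}$$
*Moreover, $\sup_{\Omega_{3R}}\rho\to0$ as $D\to0$, uniformly over $\mathcal X$.*

*Proof.* We have $F_Z=F_\emptyset+\sum_{z\in Z}J(z)$, where
$$J(z)=\int\big[b(|y-z|)-(1-\theta(|y-z|))\rho(y)^a\big]\rho(y)\,dy .$$
Delete the points of $Z$ in $B_{12R}(x)$ and insert $x$. The new set is separated, so $J(x)$ is at most the sum of $J$ over the deleted points.

Let $\mu$ and $\mu'$ be the masses of the ball and the annulus in (7). Since $\rho^a\le R^2$, and $d_Z\ge2R$ on $B_R(x)$,
$$(b(R)-R^2)\mu-R^2\mu'\le J(x)\le b(2R)\mu+b(0)\mu'.$$
Thus $\mu\le27\mu'$. The second inequality in (7) holds because $w'>0$ on $[R,17R]$.

If the last assertion failed, there would be $\rho_n$ with $D(\rho_n)\to0$ and points $x_n$ satisfying (7) with $\rho_n(x_n)\ge c$. Translate $x_n$ to the origin. A subsequence converges locally uniformly to a steady state that is positive at $0$. Its support lies in $B_R(0)$, which contradicts the first inequality in (7). ∎

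### The gain from attraction

For $r\le5R$ put $\phi_r=\frac12|x|^2+\frac12(r^2-d_Z^2)_+$, so that $\phi=\int\phi_r\,\theta'(r)\,dr$. Each $\phi_r$ is the maximum of $|x|^2/2$ and a family of affine functions, hence is convex. Therefore
$$G_r:=\int\rho\nabla\phi_r\cdot\nabla\Phi=\frac12\iint(\nabla\phi_r(y)-\nabla\phi_r(x))\cdot(y-x)\,\frac{w'(|x-y|)}{|x-y|}\rho(x)\rho(y)$$
has a nonnegative integrand.

If $x\in\Omega_r$, then $\phi_r=|\cdot|^2/2$ near $x$, and
$$(\nabla\phi_r(y)-\nabla\phi_r(x))\cdot(y-x)\ge\phi_r(y)-\phi_r(x)-\nabla\phi_r(x)\cdot(y-x)\ge\tfrac12|x-y|^2.\tag{8}$$
The left side is also at least $\frac12|x-y|^2$ whenever $|x-y|\ge20R$, because $|\nabla\phi_r(x)-x|\le5R$.

Define
$$G=\int\rho\nabla\phi\cdot\nabla\Phi,\qquad U(r)=\int_{\Omega_r}\rho V,\qquad G_{\rm far}=\iint_{|x-y|\ge20R}|x-y|\,w'(|x-y|)\rho(x)\rho(y).$$
We have shown that
$$U(r)\le4G_r,\qquad\int\chi\rho V\le4G,\qquad G_{\rm far}\le4G.\tag{9}$$

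On $B_{6R}(z)$ with $z\in Z$ we have $\nabla\phi=z+\theta(|x-z|)(x-z)$. Hence $0\le\Delta\phi\le C\eta_0(d_Z)^{q-1}$, and
$$\int\rho v\cdot\nabla\phi=\int\rho^m\Delta\phi-G.\tag{10}$$

The next lemma controls the error left by Lemma 6. Its proof is a De Giorgi iteration.

**Lemma 8.** *$H:=\sup_{\Omega_{4R}}\rho$ satisfies $H^N\le C(G+\sqrt D)$.*

*Proof.* Put $\varepsilon=G+\sqrt D$. Since $H\le A$, we may assume that $\varepsilon$ is small.

Let $3R\le r<r+2\delta\le3R+1$, and let $\tilde\phi$ be the mean of $\phi_s$ over $s\in[r+\delta,r+2\delta]$. Then
$$\Delta\tilde\phi\le C\delta^{-1}\mathbf 1_{\Omega_{r+\delta}},\qquad|\nabla\tilde\phi-\nabla\phi|\le5R.$$
By (10), $\int\rho v\cdot\nabla\tilde\phi\ge-G-5R\sqrt D$. The analogue of (10) for $\tilde\phi$, together with (9), now gives
$$U(r+2\delta)\le C\delta^{-1}\int_{\Omega_{r+\delta}}\rho^m+C\varepsilon .$$

Tile space by cubes of diameter $\sigma\delta$, with $\sigma\in(0,1)$. Those meeting $\Omega_{r+\delta}$ lie in $\Omega_r$. On half of any cube $Q$ we have $\rho\le2\rho(Q)/|Q|$. The $L^1$ Poincaré inequality therefore gives
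$$\int_Q\rho^m\le C\sigma\delta\int_Q|\nabla\rho^m|+C(\sigma\delta)^{-d(m-1)}\rho(Q)^m .$$
On these cubes, (7) implies $|\nabla\rho^m|\le\rho|v|+C\rho V$ and $\rho(Q)^2\le C\int_Q\rho V$. Summing, with $k=1+d(m-1)$, we obtain
$$U(r+2\delta)\le C_0\sigma U(r)+C_\sigma\delta^{-k}U(r)^{m/2}+C_0\varepsilon .$$

Let $U_j=U(3R+1-2^{-j})$, and suppose that $U(3R+1)>2C_0\varepsilon$. The last term can then be absorbed, so
$$U_{j+1}\le2C_0\sigma U_j+C'_\sigma2^{kj}U_j^{m/2}.$$
Put $\gamma=2^{-2k/(m-2)}$ and fix $\sigma$ with $2C_0\sigma\le\gamma/2$.

Splitting the pairs at distance $20R$ gives $U_0\le G_{\rm far}+C\sup_{\Omega_{3R}}\rho$. By (9) and Lemma 7, $U_0$ is small when $\varepsilon$ is small. So we may assume $C'_\sigma U_0^{(m-2)/2}\le\gamma/2$.

Induction now gives $U_j\le\gamma^jU_0\to0$, a contradiction. Thus $U(3R+1)\le2C_0\varepsilon$.

Finally, let $x\in\Omega_{4R}$. The ball $B_1(x)$ lies in $\Omega_{3R+1}$ and has diameter at most $R$. By (2) and (7),
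$$\rho(x)^N\le C\rho(B_1(x))^2\le CU(3R+1)\le C\varepsilon.\qquad∎$$

**Proposition 9.** *Along a solution, $F$ is locally absolutely continuous on $[1,\infty)$, and almost everywhere*
$$F'\le-\tfrac18G_{\rm far}+CD.$$

*Proof.* For fixed $Z$, (10) and (F2) give
$$F_Z'=\int\rho^m\Delta\phi-G+\mathcal S_\chi .$$
This has the form $\int\mathcal A(t,x)\cdot\mathcal B_Z(x)\,dx$. Here $\mathcal A\in L^1_{\rm loc}([1,\infty);L^1)$ does not depend on $Z$, and $\sup_Z\|\mathcal B_Z\|_\infty<\infty$. (A factor $1+|x|$ from $\nabla\phi$ is placed in $\mathcal A$.)

Consequently $F$ is locally absolutely continuous. At each Lebesgue point of $t\mapsto\mathcal A(t)\in L^1$, the formula holds for all $Z$ at once. If $F$ is also differentiable there and $Z$ is a maximizer, then $F'=F_Z'$, because $F-F_Z$ has a minimum at that time.

Apply Lemma 6 with $\omega=1$, $\eta=\eta_0(d_Z)$ and $\delta=1/16$. Its hypotheses hold by (7). With (9), it gives
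$$F'\le-\tfrac34G+C_1H^{2N}.$$
Lemma 8 and Young's inequality give $H^{2N}\le CH^NG+CD$. By Lemma 7, there is $D_0>0$ such that $D\le D_0$ implies $C_1H^{2N}\le\frac14G+CD$. For $D>D_0$ the same bound follows from $H\le A$.

Thus $F'\le-\frac12G+CD$, and (9) finishes the proof. ∎

**Proof of Theorem 1(a) and (b).** Integrate Proposition 9 and use (6). Since $M_2$ is bounded on $[0,1]$, this proves (a). It also gives
$$\int_1^\infty G_{\rm far}\,dt<\infty.\tag{11}$$

By (a) and (F1), $\{\rho(t)\}_{t\ge1}$ is precompact in $L^1\cap L^\infty$, and its limit points have the original mass and centre of mass.

Given $t_n\to\infty$, choose $s_n\in[t_n,t_n+1]$ with $D(s_n)\to0$. For every test function $\varphi$,
$$\Big|\int\varphi\,(\rho(s_n)-\rho(t_n))\Big|\le\|\nabla\varphi\|_\infty\int_{t_n}^{t_n+1}\sqrt D\,dt\to0.$$
So every limit point is a steady state, and (F3) proves (b). ∎

## 6. Proof of Theorem 1(c)

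Let $\rho_0$ have compact support. By (F4), the support is bounded on bounded time intervals.

### Higher moments

We repeat the construction with $|x|^2/2$ replaced by $\psi=(L^2+|x|^2)^n$, where $n\ge2$ and $L$ is large. Put $\omega=2n(L^2+|x|^2)^{n-1}$. Then
$$\omega\,\mathrm{Id}\le\nabla^2\psi\le2n\,\omega\,\mathrm{Id},\qquad|\nabla\log\omega|\le n/L.$$
Define $\mathsf d\ge0$ by
$$\tfrac12\omega(z)\,\mathsf d(x,z)^2=\psi(x)-\psi(z)-\nabla\psi(z)\cdot(x-z).$$

By Taylor's formula, there is $k=k(n)\ge1$ such that $\mathsf d(x,z)\ge|x-z|/k$ always, and $\mathsf d(x,z)\le k|x-z|$ when $|x-z|\le L$. For the lower bound, note that at least a third of any segment starting at $z$ lies outside $B_{|z|/2}(0)$, where $\omega\ge c_n\omega(z)$.

Set
$$S=21kR,\qquad r_0=3k^2S,\qquad\Lambda=k(r_0+1),$$
and take $L\ge4\Lambda$. Now let $\eta_0$ rise from $0$ to $1$ on $[r_0,r_0+1]$, and define $\theta$ and $b$ as before.

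For sets $Z$ whose points are at least $3\Lambda$ apart, put
$$\mathsf d_Z=\inf_{z\in Z}\mathsf d(\cdot,z),\qquad\eta=\eta_0(\mathsf d_Z),\qquad\chi=\omega\eta^q,\qquad\phi=\psi+\sum_{z\in Z}\omega(z)\,b(\mathsf d(\cdot,z)).$$
The summands are supported in the disjoint balls $\overline B_\Lambda(z)$. Let $F_n$ be the maximum over $Z$ of $\int\phi\rho+\int\chi\rho^{1+a}$.

Take a maximizer, and a point $x$ with $\eta(x)>0$. On $B_{21R}(x)$ we have $\mathsf d(\cdot,x)\le S$. We also have $\mathsf d_Z\ge2S$ there. Otherwise some $z\in Z$ would satisfy $|x-z|<3kS$, and hence $\mathsf d(x,z)<r_0$.

Replace $Z\cap B_{3\Lambda}(x)$ by $\{x\}$, as in Lemma 7. Let $\mu=\rho(B_{21R}(x))$ and $\mu'=\rho(B_{4\Lambda}(x))-\mu$. Since $\omega\le e^{4n\Lambda/L}\omega(x)$ on $B_{4\Lambda}(x)$, we obtain
$$\big[b(S)-e^{4n\Lambda/L}(b(2S)+R^2)\big]\mu\le C\mu'.$$
As $b(S)-b(2S)=\frac32S^2>R^2$, the bracket is positive for large $L$. Fix such an $L$. Then $\mu\le C\mu'$, and therefore
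$$\rho(B_1(x))\le CV(x),\qquad\rho(B_1(x))^2\le CG_{\rm far}.$$
By (2), $H=\sup_{\eta>0}\rho$ satisfies $H^N\le CG_{\rm far}$.

Near $z\in Z$ we have $\nabla\phi=\nabla\psi(z)+\eta^q(\nabla\psi-\nabla\psi(z))$. Hence $\Delta\phi\le C\omega\eta^{q-1}$. The first two derivatives of $\eta$ are bounded uniformly in $Z$.

Moreover, $\phi$ is the $\theta'$-average of the functions
$$\psi+\tfrac12\sum_z\omega(z)\big(r^2-\mathsf d(\cdot,z)^2\big)_+.$$
Each is the maximum of $\psi$ and affine functions. So (8) holds for them when $\mathsf d_Z(x)>r$, with right side $\frac12\omega(x)\mathsf d(y,x)^2$. Consequently
$$\int\rho\nabla\phi\cdot\nabla\Phi\ge\frac1{4k^2}\int\chi\rho V.$$

Differentiate as in Proposition 9, and apply Lemma 6 with $\delta=1/(4k^2)$:
$$F_n'\le CH^{2N}\int\omega\rho\le CG_{\rm far}F_n .$$
By (11) and Grönwall's inequality, $F_n$ is bounded. Thus all moments are bounded.

### The support

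By the moment bounds and (2), both $\rho(\{|x|>r/2\})$ and $\sup_{|x|\ge r}\rho$ decay faster than every power of $r$, uniformly in time.

Assume $w'\ge cr^{-s}$. For large $r$ and $r\le|x|\le r+1$,
$$\nabla\Phi\cdot\frac x{|x|}\ge\frac12\int_{|y|\le r/2}w'(|x-y|)\rho(y)\,dy-C\rho(\{|y|>r/2\})\ge\kappa:=c'r^{-s}.$$
Let $\bar p=\frac\kappa2(r+\delta-|x|)_+$, where $\delta=c''\kappa$ and $c''$ is small. For $r<|x|<r+\delta$ we have $\Delta\bar p\le0$, so
$$(m-1)\bar p\,(\Delta\bar p+\Delta\Phi)+\nabla\bar p\cdot(\nabla\bar p+\nabla\Phi)\le C\kappa\delta-\kappa^2/4\le0.$$

Let $\bar\rho$ be the density with pressure $\bar p$. Its flux vanishes continuously at $|x|=r+\delta$. Hence $\bar\rho$ is a weak supersolution in $\{|x|>r\}$ for the given drift.

For large $r$, $\rho_0$ vanishes in this region, and $p<\bar p=c''\kappa^2/2$ on $|x|=r$ at all times. By comparison, $\operatorname{supp}\rho(t)\subset\overline B_{r+\delta}$ for all $t$. ∎

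## 7. Proof of Theorem 2

Let $d=3$, $W=-1/|x|$, $m\ge3/2$ and $\rho\in\mathcal X$. We use the notation of Section 3. Let $\mathbb E$ and $\mathbb P$ refer to independent points $(x,h),(x',h')$ with law $\nu$ and an independent uniform direction $e$. Put
$$\mathcal V=\frac13\int\rho v\cdot x,\qquad\mathcal G_\epsilon=\frac12\mathbb E\big[(\zeta-\zeta')\mathcal K\big],\qquad u(h)=\iint\frac{\min(\rho(x),h)\min(\rho(y),h)}{|x-y|}\,dx\,dy.$$
Along a solution $M_2'=6\mathcal V$. The function $u$ is bounded.

**Lemma 10.** *Let $\epsilon>0$. If $D\le\epsilon^{3/2}$ and $\mathcal V\ge-\sqrt\epsilon$, then*
$$\mathcal V+\mathcal G_\epsilon\le C\sqrt\epsilon,\qquad\mathbb E[h^{3/5}\ell^2]\le C.$$
*In particular, $\mathcal V\le CD^{1/3}$ on all of $\mathcal X$.*

*Proof.* Since $|x\cdot e-\zeta|\le\ell$,
$$\mathcal V=\mathbb E[(x\cdot e)(v\cdot e)]\le\mathbb E[\zeta\,v\cdot e]+\sqrt D\,(\mathbb E\ell^2)^{1/2}.$$
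After an integration by parts, the pressure term in (3) equals $\int\Pi(\rho)$, where
$$\Pi(s)=m\int_0^s\min(\sigma,\epsilon)\,\sigma^{m-2}\,d\sigma\le C\sqrt\epsilon\,s\qquad(0\le s\le A).$$
Here we used $\min(\sigma,\epsilon)\le\sqrt{\sigma\epsilon}$ and $m\ge3/2$.

For $h>\epsilon$, polar coordinates about $x$ give
$$\int_{S^2}\ell^2\,de\le C\int_{\{\rho>h\}}\frac{dy}{|x-y|}.$$
Therefore
$$\int_{\{\rho>h\}}\int_{S^2}\ell^2\,de\,dx\le Ch^{-2}u(h).\tag{12}$$
Combining these estimates, for every $\epsilon>0$ we have
$$\mathcal V+\mathcal G_\epsilon\le C\sqrt\epsilon+C\sqrt D\Big(\int_\epsilon^\infty h^{-2}u(h)\,dh\Big)^{1/2}.\tag{13}$$

By Lemma 4, the integrand of $\mathcal G_\epsilon$ is nonnegative. Keeping only the pairs with $h,h'\le\epsilon$ gives $\mathcal G_\epsilon\ge u(\epsilon)/6$.

Now assume the hypotheses, and let $B=\sup_{h\ge\epsilon}u(h)/\sqrt h<\infty$. Apply (13) with any $\epsilon'\ge\epsilon$ in place of $\epsilon$:
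$$u(\epsilon')\le C\sqrt{\epsilon'}+C\epsilon^{3/4}(\epsilon')^{-1/4}\sqrt B\le C\sqrt{\epsilon'}\,(1+\sqrt B).$$
Hence $B\le C$. The first conclusion now follows from (13). The second follows from (12), because $\int_0^Ah^{3/5-3/2}\,dh<\infty$.

For the last assertion, take $\epsilon=D^{2/3}$ when $\mathcal V>0$. ∎

*Step 1: good times.* Since $\int D\,dt<\infty$, Hölder's inequality gives $\int_1^TD^{1/3}\,dt=o(T^{2/3})$. Lemma 10 and $M_2\ge0$ then imply
$$M_2(T)=o(T^{2/3}),\qquad\int_1^T|\mathcal V|\,dt=o(T^{2/3}).$$
For every large integer $T$ we can therefore choose $t_T\in[T,2T]$ with $D\le T^{-1}$ and $|\mathcal V|\le T^{-1/3}$. At these times, take $\epsilon=T^{-2/3}$. Lemma 10 gives
$$\mathcal G_\epsilon\le CT^{-1/3},\qquad\mathbb E[h^{3/5}\ell^2]\le C.\tag{14}$$

*Step 2: tightness.* Put $\xi=x-x'$, and consider the event
$$\mathcal E=\{|\xi\cdot e|\ge2(\ell+\ell')\}.$$
On $\mathcal E$, for all $y\in I$ and $y'\in I'$, the ratio of $(y-y')\cdot e$ to $\xi\cdot e$ lies in $[\frac12,\frac32]$. Hence
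$$(\zeta-\zeta')\mathcal K\ge c\,\frac{(\xi\cdot e)^2}{|\xi|^3}\quad\text{on }\mathcal E.$$

The variable $|\xi\cdot e|/|\xi|$ is uniform on $[0,1]$, and $\mathbb E|\xi|^2=o(T^{2/3})$. So $T^{1/3}(\xi\cdot e)^2/|\xi|^3\to\infty$ in probability. The first bound in (14) then forces $\mathbb P(\mathcal E)\to0$.

By the second bound in (14), the variables $h^{3/10}\ell$ are tight as $T\to\infty$. It follows that $\min(h,h')^{3/10}|\xi|$ is tight. Given $\gamma>0$, choose $\Lambda$ such that
$$\mathbb P\big(|\xi|>\Lambda\min(h,h')^{-3/10}\big)\le\gamma\quad\text{for all large }T.$$
Recall that $\nu$ is a restriction of Lebesgue measure. Integrating first over the point with the lower height gives
$$\mathbb P(h\le h_0)^2\le\gamma+C\Lambda^3\int_0^{h_0}h^{-9/10}\,dh=\gamma+C'\Lambda^3h_0^{1/10}.$$
So $1/h$ is tight, and therefore $|\xi|$ is tight. After centring at their coordinatewise medians, the densities $\rho(t_T)$ are tight.

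*Step 3: convergence.* Since $D(t_T)\to0$, a subsequence of these translates converges in $L^1\cap L^\infty$ to a steady state of mass one. By (F3), this is a minimizer of $E$.

The energy is continuous under this convergence and nonincreasing in time. Hence $E(t)\downarrow\min E$, and $\rho(t_n)$ is a minimizing sequence for every $t_n\to\infty$. By (F3), $\rho(t)$ converges to $\rho_\infty$ in $L^1$ up to translations. By (F1), the convergence is also uniform. ∎

## 8. Proof of Proposition 3

Let $\rho=\sum m_i\delta_{x_i}$ and $\phi=\frac12|x|^2+\frac12(9R^2-d_Z^2)_+$. Let $F$ be the maximum of $\int\phi\,d\rho$ over sets $Z$ whose points are at least $7R$ apart. Then $M_2\le2F\le M_2+9R^2$, and $F$ is locally Lipschitz in time.

Fix a maximizer at time $t$. For $d_Z(x_i)\ge3R$, the exchange argument of Lemma 7 gives $\mu_i\le3\mu_i'$, where
$$\mu_i=\rho(B_R(x_i)),\qquad\mu_i'=\rho(B_{10R}(x_i))-\mu_i.$$

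Put $g_i=z$ if $x_i\in B_{3R}(z)$ for some $z\in Z$, and $g_i=x_i$ otherwise. This is a subgradient of $\phi$ at $x_i$. Hence
$$F(t)-F(s)\le\sum m_i\,g_i\cdot(x_i(t)-x_i(s))\qquad(s<t).$$
So almost everywhere
$$F'\le-\frac12\sum_{x_i\ne x_j}m_im_j\tau_{ij},\qquad\tau_{ij}=(g_i-g_j)\cdot\nabla W(x_i-x_j).$$

A negative $\tau_{ij}$ requires $|x_i-x_j|<R$, with at least one of the two particles outside all the balls. In that case $\tau_{ij}\ge-4R\delta$.

If $x_i$ is outside all the balls and $R\le|x_i-x_j|<10R$, then (8) gives $\tau_{ij}\ge24R\delta$. Therefore
$$\sum m_im_j\tau_{ij}\ge\sum_{d_Z(x_i)\ge3R}m_i\big(24R\delta\,\mu_i'-8R\delta\,\mu_i\big)\ge0.$$
Thus $F$ is nonincreasing. ∎
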